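# Singularity degree of sparse structured random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the singularity at the origin of the limiting eigenvalue distribution of Hermitian block random matrices whose rows have a bounded mean number of non-zero entries. The block pattern is arbitrary, and the entries may have any law in a class that contains the real and complex Gaussians. Apart from an atom, the mass of $[-\varepsilon,\varepsilon]$ is either of order $\varepsilon^{1-\sigma}$ or asymptotic to a multiple of $|\log\varepsilon|^{-2k/(k-1)}$ with an integer $k\ge2$. A finite dimensional variational problem decides between the two cases and yields $\sigma$, $k$ and the multiple. For the Erdős–Rényi graph with real Gaussian weights, $\sigma$ is an explicit function of the mean degree $c$. At $c=e$ the power law gives way to a Dyson singularity of order $|\log\varepsilon|^{-4}$.

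## 1 Introduction

The eigenvalue density of a large Hermitian random matrix depends on how the variance is distributed among its entries. For $K\times K$ blocks of constant variance the density is computed from the vector Dyson equation, and it is bounded outside any neighbourhood of the origin [1]. At the origin, zero blocks can make it diverge. Krüger and Renfrew [20] classified these divergences. Unless there is an atom, the density behaves like $|x|^{-\sigma}$ with
$$\sigma=\frac{\ell}{\ell+2},$$
where $\ell$ is the length of a longest chain of blocks determined by the zero pattern. They call $\sigma$ the *singularity degree*. Later work treats microscopic limits [10] and binary matrix pencils [14].

This theory requires the number of non-zero entries per row to diverge. When that number stays bounded, the matrix is a weighted inhomogeneous Erdős–Rényi graph. Its eigenvalue distribution still has a limit $\rho$ [2, 4, 5, 17, 23], but the Dyson equation is replaced by an equation for probability laws,
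$$g_i\overset{d}{=}\Big(\eta+\sum_{j=1}^K\sum_{l=1}^{N_{ij}}a_{ij}^{(l)}g_j^{(l)}\Big)^{-1},\qquad \eta>0. \tag{1.1}$$
Here $N_{ij}$ is Poisson with mean $c_{ij}$, the $a_{ij}^{(l)}$ are squared moduli of entries, the $g_j^{(l)}$ are copies of $g_j$, and all variables on the right are independent.

The behaviour of $\rho$ at the origin has been studied mostly for a single block with mean degree $c$. Following predictions of Bauer and Golinelli [3], the atom at zero was computed by Bordenave, Lelarge and Salez [6]. It does not depend on the weights [13], and it is not analytic at the Karp–Sipser threshold $c=e$ [15]. For unweighted graphs, Coste and Salez [8] proved that the remaining mass of $[-\varepsilon,\varepsilon]$ is $o(\varepsilon^2)$ for $c<e$ and is not $o(\varepsilon)$ for $c>e$.

Simulations of sparse matrices have suggested two different kinds of divergence. Evangelou and Economou [11, 12] reported a density of type $1/|x|$. This resembles Dyson's disordered chain, where the mass is asymptotic to a multiple of $|\log\varepsilon|^{-2}$ [9, 19]. Kühn [22] found an integrable power law for Gaussian weights at $c=4$. To our knowledge, the order of the singularity for Gaussian weights has not been determined for any value of $c$.

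In this work we classify the singularity for every block pattern, in Theorem 2.5. The answer is read off from the maximizers $p$ of an explicit function on $[0,1]^K$. Each maximizer has an exponent $s_p$, defined by a Cramér condition of the kind familiar from random recursions [16]. If all $s_p$ are positive, there is a power law with
$$\frac{2}{1-\sigma}=\sum_p\frac1{s_p}.$$
This takes the place of the identity $2/(1-\sigma)=\ell+2$ of [20]. If some $s_p$ vanishes, the singularity is logarithmic and we obtain its exact asymptotics. For a single block, a Dyson singularity thus occurs at exactly one mean degree, and its exponent is $4$ rather than $2$.

The proof follows the law of $\log g_i$, which spreads over an interval of length $2\log(1/\eta)$. All but a bounded part of this interval is covered by *plateaus*, one for each maximizer, on which the law has little mass. A first integral of (1.1) ties the length of each plateau to the spectral mass below $\eta$. Summing the lengths gives the theorem.

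Several ingredients have precedents. The importance of the number and degeneracy of the maximizers was recognized in [8], which also uses a counting identity related to Lemma 3.1. First integrals of similar non-local equations appear in random matching [24] and in spatial coupling [21]. Lemma 4.2 adapts the extreme point argument of Choquet and Deny [7].

## 2 Main results

Let $C=(c_{ij})_{i,j=1}^K$ be symmetric with non-negative entries, and let $w_{ij}$, $i\le j$, be real or complex random variables. The Hermitian matrix $H$ consists of $K\times K$ blocks of size $n$. It has zero diagonal and independent entries above the diagonal. An entry in block $(i,j)$ is a copy of $w_{ij}$ with probability $c_{ij}/n$ and is zero otherwise. We set $a_{ij}=a_{ji}:=|w_{ij}|^2$.

**Assumption 2.1** (Entries). *There are $\beta\in(0,1]$ and $t_0>0$ with the following property. Whenever $c_{ij}>0$, we have $\mathbb E a_{ij}^t<\infty$ for $|t|<\beta$, and the law of $a_{ij}$ dominates a positive multiple of $t^{\beta-1}dt$ on $(0,t_0)$.*

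Real entries with finite mean and a bounded density that is bounded below near zero satisfy this with $\beta=1/2$. Complex entries with finite variance and such a planar density satisfy it with $\beta=1$. In particular, Gaussian entries with any variance profile are covered.

We use the following standard consequence of local convergence to a multi-type Poisson tree and of the Schur complement formula [4, 5]. As $n\to\infty$, the eigenvalue distribution of $H$ converges weakly in probability to a deterministic measure $\rho$. For every $\eta>0$ there is a solution $g_i\in(0,1/\eta]$ of (1.1) such that
$$\int\frac{\eta}{x^2+\eta^2}\,\rho(dx)=\frac1K\sum_i\mathbb E g_i. \tag{2.1}$$
Unbounded entries are reduced to bounded ones by truncation, the rank inequality, and passing to a weak limit in (1.1). We write
$$\kappa:=\rho(\{0\}),\qquad \mathcal N(\varepsilon):=\rho([-\varepsilon,\varepsilon])-\kappa .$$

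We first bring $C$ into a normal form. If $C$ is reducible, then $\rho$ is a convex combination of the measures of its components. If $C$ is irreducible and the graph $\{c_{ij}>0\}$ has a loop or an odd cycle, we replace $C$ by $\left(\begin{smallmatrix}0&C\\C&0\end{smallmatrix}\right)$, keeping the entry laws. This changes neither the limiting tree nor $\rho$. We may therefore assume from now on that

*$C\neq 0$ is irreducible, and there are signs $\chi_i\in\{\pm1\}$, with $\chi_1=1$, such that $c_{ij}>0$ implies $\chi_i=-\chi_j$.*

Operations on vectors are entrywise. We write $\langle x\rangle=\frac1K\sum_ix_i$, $\langle x,y\rangle=\langle xy\rangle$, and $D(x)$ for the diagonal matrix with diagonal $x$. Define
$$M(p):=2\langle p-p\log p\rangle-\langle p,Cp\rangle-1,\qquad p\in[0,1]^K,$$
and let $\mathcal Z$ be the set of its maximizers.

**Proposition 2.2** (Atom at zero). *We have $\kappa=\max M$.*

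This extends the formula of [6] to block models and is proved in Section 4. If $p$ is the indicator of a set $I$ on which $C$ vanishes, then $M(p)=(2|I|-K)/K$. The maximizers therefore play the role of the maximal zero blocks in [20].

For $|t|<\beta$ set
$$S(t):=\big(c_{ij}\,\mathbb E a_{ij}^{\chi_it}\big)_{i,j=1}^K,$$
so that $S(t)^{\mathsf T}=S(-t)$. Let $r_p(t)$ be the spectral radius of $D(p)S(t)$. The next lemma is proved in Appendix B.

**Lemma 2.3** (Maximizers). *The set $\mathcal Z$ is a finite subset of $(0,1)^K$, and its elements have distinct first coordinates. Every $p\in\mathcal Z$ satisfies $p=e^{-Cp}$ and has the following properties.*

1. *The function $r_p$ is even and analytic, with $r_p(0)\le1$, $r_p'>0$ on $(0,\beta)$ and $r_p(\beta-)=\infty$.*
2. *The Hessian of $M$ at $p$ is negative definite on vectors with vanishing first coordinate. It is negative definite on $\mathbb R^K$ if and only if $r_p(0)<1$.*
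3. *For small $x$, let $q(x)$ maximize $M$ among the points near $p$ with first coordinate $p_1+x$. There are $d_p>0$ and an integer $k_p\geq1$ such that*
$$U_p(x):=M(p)-M(q(x))=d_p\,x^{2k_p}+O(|x|^{2k_p+1}).$$
*Moreover, $k_p=1$ if and only if $r_p(0)<1$.*

**Definition 2.4** (Exponent and width). *For $p\in\mathcal Z$, let $s_p\in[0,\beta)$ be the unique solution of $r_p(s_p)=1$. If $s_p=0$, let $\phi>0$ solve $D(p)C\phi=\phi$ with $\phi_1=1$, and set*
$$V_p:=\frac1{2K}\min_{x\in\mathbb R^K}\sum_{i,j}c_{ij}\phi_i\phi_j\,\mathbb E(\log a_{ij}+x_i+x_j)^2,\qquad
\Lambda_p:=\frac{V_p^{1/2}}{d_p^{1/(2k_p)}}\int_{\mathbb R}\frac{dt}{\sqrt{1+t^{2k_p}}}.$$

Note that $V_p>0$, because the $a_{ij}$ are not constant. We can now state the main result, whose proof is at the end of Section 5.

**Theorem 2.5** (Classification of singularities). *Suppose that Assumption 2.1 holds.*

*(i) If $s_p>0$ for all $p\in\mathcal Z$, then for $\varepsilon\in(0,1]$ small enough*
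$$\mathcal N(\varepsilon)\asymp\varepsilon^{1-\sigma},\qquad \sigma=1-2\Big(\sum_{p\in\mathcal Z}\frac1{s_p}\Big)^{-1}.$$

*(ii) Otherwise $k:=\max_{p\in\mathcal Z}k_p\ge2$, and*
$$\lim_{\varepsilon\downarrow0}\,|\log\varepsilon|^{\frac{2k}{k-1}}\,\mathcal N(\varepsilon)=\Big(\frac12\sum_{p\in\mathcal Z:\,k_p=k}\Lambda_p\Big)^{\frac{2k}{k-1}}.$$

For a single block everything is explicit. Given $c>0$, define $\lambda\in(0,1]$ by $c=\lambda e^\lambda$ if $c\le e$. If $c>e$, define it by
$$\lambda=\frac t{\sinh t},\qquad c=\lambda e^{t\coth t},\qquad t>0 .$$

**Corollary 2.6** (Erdős–Rényi graph). *Let $H$ be the Erdős–Rényi graph of mean degree $c$, with weights $w$ satisfying Assumption 2.1. For $c\ne e$, let $s>0$ solve $\lambda^2\,\mathbb E|w|^{2s}\,\mathbb E|w|^{-2s}=1$. Then*
$$\mathcal N(\varepsilon)\asymp\varepsilon^{2s}\quad(c<e),\qquad \mathcal N(\varepsilon)\asymp\varepsilon^{s}\quad(c>e).$$
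*At $c=e$,*
$$\lim_{\varepsilon\downarrow0}|\log\varepsilon|^4\,\mathcal N(\varepsilon)=\frac{3\,\Gamma(1/4)^8}{8e\pi^2}\,\big(\operatorname{Var}\log|w|\big)^2 .$$
*For centred real Gaussian weights, $\sigma=\frac2\pi\arcsin\lambda^2$ if $c<e$, and $\sigma=\frac12+\frac1\pi\arcsin\lambda^2$ if $c>e$.*

**Remark 2.7.** With real Gaussian weights, $\mathcal N(\varepsilon)/\varepsilon$ therefore diverges for every $c$. At $c=4$, the case simulated in [22], we get $\sigma\approx0.63$. Our results concern the mass that the limit $\rho$ gives to small intervals. We do not prove pointwise asymptotics for a density, the existence of a limiting constant in case (i), or bounds on the smallest non-zero eigenvalue at finite $n$. Entries of constant modulus are not covered.

In Section 3 we derive two exact identities from (1.1). In Section 4 we locate the plateaus, and in Section 5 we compute their lengths. The appendices contain the proofs of Corollary 2.6 and of two elementary lemmas.

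### Notation

We write $\varphi\lesssim\varphi'$ if $\varphi\le\mathrm{const}\cdot\varphi'$ with a constant depending only on $C$ and the entry laws, and $\varphi\asymp\varphi'$ if both inequalities hold. For a function $\varphi$ and a measure $\nu$ we set
$$\varphi*\nu(y)=\int\varphi(y-z)\,\nu(dz),\qquad \widehat\varphi(t)=\int\varphi(z)e^{-tz}\,dz.$$
Primed random variables are independent of unprimed ones. Euler's constant is $\gamma$, and $\psi=\Gamma'/\Gamma$. Throughout, $T:=\log(1/\eta)$ is large.

## 3 Conservation laws

By (2.1),
$$F:=\eta\langle\mathbb Eg\rangle=\kappa+\mathcal E,\qquad \mathcal E=\mathcal E(\eta):=\int_{x\ne0}\frac{\eta^2}{x^2+\eta^2}\,\rho(dx).$$
Thus $F\to\kappa$ as $T\to\infty$, and our task is to find the asymptotics of $\mathcal E$. Let $\nu_i$ be the law of $Y_i:=\chi_i\log g_i$, and put
$$u_i(y):=\mathbb E\exp(-e^{\chi_iy}/g_i)=\mathbb E\exp\big(-e^{\chi_i(y-Y_i)}\big).$$
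Taking Laplace transforms in (1.1) gives
$$-\log u_i(y)=e^{\chi_iy-T}+\sum_jc_{ij}\,\mathbb E\big[1-\exp(-a_{ij}e^{\chi_iy}g_j)\big]. \tag{3.1}$$
With $h_i(z):=\exp(\chi_iz-e^{\chi_iz})$ we have $u_i'=-\chi_i\,h_i*\nu_i$. In particular, $u_1$ decreases strictly from $1$ to $0$, and
$$\Phi:=-u_1'=h_1*\nu_1$$
is a probability density.

The first identity compares $F$ with a fractional vertex cover of the tree.

**Lemma 3.1** (Cover bound). *Let $p=e^{-Cp}$. Then $F\ge M(p)$. Moreover, for $L,\delta>0$ there is $c_0>0$, independent of $T$, such that $F\ge M(p)+c_0$ whenever some $y\ge-T-L$ satisfies*
$$u_1(y-L)\ge p_1+\delta,\qquad u_1(y+L)\le p_1-\delta .$$

*Proof.* Couple each $g_i$ with a mark $m_i\in\{0,1\}$ of mean $p_i$. Given such couplings, mark the terms on the right of (1.1), let $Z_i$ be the sum of their marks, and give the result the mark $\mathbf 1(Z_i=0)$. Since $Z_i$ is Poisson with mean $(Cp)_i=-\log p_i$, this operation preserves both marginals. It is continuous on the compact convex set of tuples of couplings, so it has a fixed point by the Schauder–Tychonoff theorem. We use this fixed point, so that $m_i=\mathbf 1(Z_i=0)$.

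Multiply the identity $1=\eta g_i+g_i\sum a_{ij}^{(l)}g_j^{(l)}$ by a bounded function $\varphi(Z_i)$ and apply the Mecke formula for Poisson processes. With $v_{ij}:=1+a_{ij}g_ig_j'$ this gives
$$\mathbb E\varphi(Z_i)=\eta\,\mathbb E[\varphi(Z_i)g_i]+\sum_jc_{ij}\,\mathbb E\big[\varphi(Z_i+m_j')(1-1/v_{ij})\big]. \tag{3.2}$$
Take $\varphi(Z)=\min(Z,2)-1$ and average over $i$. The left side becomes $1-2\langle p\rangle+\langle p\log p\rangle=-M(p)$. Since $\varphi\ge-1$, symmetrizing in $i,j$ yields
$$F-M(p)\ge\frac1{2K}\sum_{i,j}c_{ij}\,\mathbb E\big[\Sigma_{ij}(1-1/v_{ij})\big],\qquad \Sigma_{ij}:=\varphi(Z_i+m_j')+\varphi(Z_j'+m_i).$$
If $Z_i=0$ or $Z_j'=0$, then $\Sigma_{ij}=0$. Otherwise $\Sigma_{ij}=\varphi(Z_i)+\varphi(Z_j')\ge0$. This proves the first claim.

For the second claim put $\tilde g:=e^{-y}g_1$. If $L'=L'(L,\delta)$ is large, the hypotheses imply
$$\mathbb P(\tilde g>1/L')\ge p_1+\delta/2,\qquad \mathbb P(\tilde g\ge L')\le p_1-\delta/2.$$
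Hence each of the events $\{Z_1\ge1,\ \tilde g>1/L'\}$ and $\{m_1=1,\ \tilde g<L'\}$ has probability at least $\delta/2$.

Choose $j$ with $c_{1j}>0$. With probability bounded below, the sum defining $g_j'$ has exactly two terms, both of type $1$, both realizing the second event, and both with weight $a\le L'$. Then $Z_j'=2$ and $e^yg_j'\ge(e^L+2L'^2)^{-1}$. Together with the first event this gives $\Sigma_{1j}\ge1$ and a positive lower bound on $g_1g_j'$, uniformly in $T$. The claim follows. ∎

The second identity is a first integral in the variable $y$. It involves the kernel
$$\xi(\tau,\tau',\theta):=(1-e^{-\tau})(1-e^{-\tau'})-\frac{1-e^{-\tau v}-e^{-\tau'v}}{v},\qquad v:=1+\frac{\theta}{\tau\tau'} .$$

**Lemma 3.2** (First integral). *For $y\in\mathbb R$ and $\zeta\in\mathbb R^K$, set $q_i:=u_i(y+\zeta_i)$ and $\tau_i:=e^{\chi_i(y+\zeta_i-Y_i)}$. Then*
$$F=M(q)+\Xi+R,\qquad \Xi:=\frac1K\sum_{i,j}c_{ij}\,\mathbb E\,\xi\big(\tau_i,\tau_j',a_{ij}e^{\chi_i\zeta_i+\chi_j\zeta_j}\big), \tag{3.3}$$
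*where $0\le R\le\frac2K\sum_ie^{|y+\zeta_i|-T}\,\mathbb E\min(\tau_i,1/\tau_i)$.*

*Proof.* Regard (3.1) as an identity in $t=e^{\chi_iy}$. Multiply it by $-du_i/dt=\mathbb E\,g_i^{-1}e^{-t/g_i}$ and integrate over $0<t<t_i:=e^{\chi_i(y+\zeta_i)}$. The result is
$$1-q_i+q_i\log q_i=R_i+\sum_jc_{ij}\,\mathbb E\,\iota(\tau_i,v_{ij}),\qquad \iota(\tau,v):=1-e^{-\tau}-\frac{1-e^{-\tau v}}v ,$$
where
$$R_i=\eta\,\mathbb E\Big[g_i\int_0^{\tau_i}xe^{-x}dx\Big]\le\eta t_i\,\mathbb E\min(\tau_i,1/\tau_i).$$
At the arguments in (3.3) we have $v=v_{ij}$, and
$$\xi=\iota(\tau,v)+\iota(\tau',v)+e^{-\tau-\tau'}-(1-1/v).$$
Sum this against $c_{ij}/K$ and take expectations. By (3.2) with $\varphi=1$, the last term contributes $-(1-F)$. Therefore
$$\Xi=2\langle1-q+q\log q\rangle-\frac2K\sum_iR_i+\langle q,Cq\rangle-(1-F),$$
which is (3.3). ∎

We need two properties of $\xi$, proved in Appendix C.

**Lemma 3.3** (The kernel). *For $0<b\le1$,*
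$$|\xi(\tau,\tau',\theta)|\lesssim(\theta^b+\theta^{-b})\,e^{-b|\log\tau|-b|\log\tau'|}.$$
*Let $J_t(\theta):=\iint\xi(\tau,\tau',\theta)(\tau\tau')^{t-1}\,d\tau\,d\tau'$. Then $J_0(\theta)=\frac12(\log\theta+2\gamma)^2$, and for $0<|t|<1$*
$$J_t(\theta)=\frac{\Gamma(1+t)^2}{t^2}+\Gamma(1+t)\Gamma(1-t)\,\theta^t\Big(\frac{\log\theta-\psi(1+t)-\psi(1-t)}t-\frac1{t^2}\Big).$$

## 4 Plateaus

We show in this section that $\Phi$ is small exactly where $u$ is close to a maximizer $p$. There, the measures $\nu_i$ are described by the linear equation
$$\nu_i=p_i\sum_jc_{ij}\;\nu_j*\operatorname{Law}(-\chi_i\log a_{ij}). \tag{4.1}$$
By a *solution* of (4.1) we mean a tuple of non-negative, locally finite measures. For a solution we again write $\Phi=h_1*\nu_1$.

**Lemma 4.1** (Harnack inequality). *There is $s_0\in(0,\beta)$ such that, for all $i$, all $|y|\le T$ and all $z\in\mathbb R$,*
$$\nu_i([z,z+1])\lesssim e^{s_0|y-z|}\,\Phi(y),\qquad \Phi(y)\gtrsim e^{-s_0(T-|y|)} . \tag{4.2}$$
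*For $p\in\mathcal Z$, every solution of (4.1) satisfies the first bound for all $y$, and also $\nu_i(dy)\gtrsim\Phi(y)\,dy$.*

*Proof.* Let $\bar\nu_i$ be the image of $\nu_i$ under $y\mapsto\chi_iy$, and set
$$G_i(x):=\int_{[x,\infty)}e^{-\beta(x'-x)}\,\bar\nu_i(dx').$$
Fix $\ell_0\ge1$ with $e^{-\ell_0}<t_0$, and let $c_{ij}>0$.

*Step 1: One term.* With probability $c_{ij}\exp(-\sum_lc_{il})$, the sum in (1.1) consists of a single term, of type $j$. Given $\log g_j=x'$, the value $\log g_i=x$ then corresponds to $a_{ij}=(e^{-x}-\eta)e^{-x'}\le e^{-x-x'}$. By Assumption 2.1 and $\beta\le1$, the conditional law of $\log g_i$ has density $\gtrsim e^{-\beta(x+x')}$ when $x<T$ and $x+x'\ge\ell_0$. Thus
$$\bar\nu_i(dx)\gtrsim G_j(\ell_0-x)\,dx\quad(x<T),\qquad G_i(x)\gtrsim\int_x^Te^{-\beta(x'-x)}G_j(\ell_0-x')\,dx' . \tag{4.3}$$
For a solution of (4.1) the same holds with $T=\infty$, because $p_i\ge\exp(-\sum_lc_{il})$. In particular, its $G_j$ are finite.

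*Step 2: Exponent $\beta$.* Let $|x|,|x''|\le T-\ell_0-1$. Restrict the integral in (4.3) to the unit interval starting at $\max(x,\ell_0-x'')$. Since $e^{-\beta x}G_j(x)$ is non-increasing, we get
$$G_i(x)\gtrsim e^{-\beta|x+x''|}G_j(x''). \tag{4.4}$$
By irreducibility, $G_i(\chi_iy)\asymp G_1(y)$ for all $i$, and $G_1(y')\lesssim e^{\beta|y-y'|}G_1(y)$, in this range of arguments.

*Step 3: A smaller exponent.* Let $I:=[-T+2\ell_0+1,\,T-2\ell_0-1]$ and $x,x+L\in I$. For $x'\in[x,x+L]$, (4.4) gives
$$G_j(\ell_0-x')\gtrsim e^{-\beta(x+L-x')}G_i(x+L).$$
Inserting this into (4.3) yields $G_i(x)\gtrsim Le^{-\beta L}G_i(x+L)$, with a constant independent of $L$. Apply this to $i=1$ and to a neighbour of $1$. For a large fixed $L$ we obtain $G_1(y)\ge2e^{-\beta L}G_1(y\pm L)$ whenever both points lie in $I$. By iteration,
$$G_1(y')\lesssim e^{s_0|y-y'|}G_1(y)\quad(y,y'\in I),\qquad s_0:=\beta-L^{-1}\log2>0 .$$

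On $I$ we now have $\nu_i([y,y+1])\lesssim G_1(y)$ and, by (4.3), $\nu_i(dy)\gtrsim G_1(y)\,dy$. For finite $T$, each $\bar\nu_i$ has an atom of mass $\exp(-\sum_lc_{il})$ at $T$. Hence $G_1\asymp1$ at both ends of $I$. As the $\nu_i$ are probability measures, it follows that $\nu_i([z,z+1])\lesssim e^{s_0|y-z|}G_1(y)$ for $y\in I$ and all $z$.

Since $0<h_1(z)\lesssim e^{-|z|}$ and $s_0<1$, we conclude that $\Phi\asymp G_1$ on $I$ and $\Phi\asymp1$ on $[-T,T]\setminus I$. All claims follow. ∎

Fix $b\in(s_0,\beta)$, and call a continuous function $\varphi$ *localized* if $|\varphi(z)|\lesssim e^{-b|z|}$. By (4.2), for $|y|\le T$ and localized $\varphi$,
$$|\varphi*\nu_i(y)|\lesssim\Phi(y),\qquad e^{|y|-T}\lesssim\varsigma(y)\Phi(y),\qquad \varsigma(y):=e^{-(1-s_0)(T-|y|)} . \tag{4.5}$$

For $p\in\mathcal Z$ and $s=s_p$, let $\phi^\pm>0$ be the Perron–Frobenius vectors with
$$D(p)S(\pm s)\phi^\pm=\phi^\pm,\qquad \phi_1^\pm=1/\Gamma(1\mp s).$$

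**Lemma 4.2** (Liouville property). *Let $p\in\mathcal Z$. Every solution of (4.1) with $\Phi(0)=1$ has the form*
$$\nu_i(dz)=\big(A\phi_i^-e^{-sz}+B\phi_i^+e^{sz}\big)\,dz,\qquad A,B\ge0,\quad A+B=1 . \tag{4.6}$$

*Proof.* These solutions form a convex set. It is vaguely compact by Lemma 4.1 and $\mathbb Ea_{ij}^{\pm b}<\infty$. Let $\nu$ be an extreme point. Any solution bounded by a multiple of $\nu$ is then proportional to $\nu$.

By Lemma 4.1 this applies to $\varphi*\nu$ for any continuous, compactly supported probability density $\varphi$. Hence each $\nu_i$ has a continuous density, comparable to $\Phi$. It then also applies to every translate of $\nu$. Therefore $\nu_i=\phi_ie^{tz}dz$ with $\phi>0$ and $|t|\le s_0$.

Equation (4.1) now reads $D(p)S(t)\phi=\phi$. So $r_p(t)=1$, that is, $t=\pm s$. The normalization of $\phi^\pm$ matches $\Phi(0)=1$, because $\widehat h_i(t)=\Gamma(1-\chi_it)$. The Krein–Milman theorem finishes the proof. ∎

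Equation (3.1) and its derivative can be written as
$$-\log u_i-(Cu)_i=e^{\chi_iy-T}+\sum_j\Omega_{ij}*\nu_j, \tag{4.7}$$
$$\frac{h_i*\nu_i}{u_i}=e^{\chi_iy-T}+\sum_jh_{ij}*\nu_j, \tag{4.8}$$
with the kernels
$$\Omega_{ij}(z):=c_{ij}\,\mathbb E\big[1-\exp(-a_{ij}e^{\chi_iz})-\exp(-e^{-\chi_iz})\big],\qquad h_{ij}(z):=c_{ij}\,\mathbb E\,h_i(z+\chi_i\log a_{ij}).$$
These are localized, since $\mathbb Ea_{ij}^{\pm b}<\infty$. Lemma 3.3 and (4.5) also show that, for $|y|\le T$ and bounded $\zeta$, the terms in (3.3) satisfy
$$|\Xi|\lesssim\Phi(y)^2,\qquad R\lesssim\varsigma(y)\Phi(y)^2 . \tag{4.9}$$

**Proposition 4.3** (Plateaus). *Let $T\to\infty$ along a sequence and let $y=y(T)$. The following are equivalent.*

*(a) $|y|\le T$ eventually, and $\Phi(y)\to0$.*

*(b) The distance from $u_1(y)$ to $\{p_1:p\in\mathcal Z\}$ tends to zero.*

*If $u_1(y)\to p_1$ with $p\in\mathcal Z$, then $u(y)\to p$ and $\varsigma(y)\to0$. Moreover, the measures $\nu_i(y+dz)/\Phi(y)$ are vaguely precompact, and all their limits have the form (4.6).*

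*Proof of Propositions 4.3 and 2.2.*

*Step 1: (a) implies (b).* Assume (a) and pass to a subsequence with $u(y)\to p\in[0,1]^K$. By (3.3) and (4.9), $\kappa=M(p)$. Lemma 3.1, applied to a maximizer, gives $\kappa\ge\max M$. Hence $p\in\mathcal Z$, which proves (b). Sequences satisfying (a) exist because $\int\Phi=1$, so Proposition 2.2 follows as well.

*Step 2: Limits under (a).* By (4.2), $\varsigma(y)\to0$ and the rescaled measures are precompact. Integrals of localized functions converge along with them. Let $\nu^\infty$ be a limit. For fixed $z$ we have $u(y+z)\to p$ by (4.5). Thus (4.8) gives
$$h_i*\nu_i^\infty=p_i\sum_jh_{ij}*\nu_j^\infty .$$
This is (4.1) for $\nu^\infty$, convolved with $h_i$. The convolution can be cancelled by uniqueness of Laplace transforms, since for any measure $\nu$
$$h_i*\nu(z)=t\int \exp(-te^{-\chi_iz'})\,e^{-\chi_iz'}\,\nu(dz'),\qquad t=e^{\chi_iz}.$$
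Now apply Lemma 4.2.

*Step 3: (b) implies (a).* Let $u_1(y)\to p_1$ with $p\in\mathcal Z$. By (3.1) and $g_j\le e^T$,
$$u_1(y)\le\exp(-e^{y-T}),\qquad 1-u_1(y)\le e^{y-T}+\sum_jc_{1j}\,\mathbb E\min(1,a_{1j}e^{y+T}).$$
Since $0<p_1<1$, it follows that $|y|\le T+L$ for a constant $L\ge1$.

Suppose that (a) fails. Recall that $\Phi(\pm T)\gtrsim1$. Along a subsequence, $\Phi$ is then bounded below at some point within distance $L$ of $y$. As $\Phi=h_1*\nu_1$, the measure $\nu_1$ has mass bounded below within a bounded distance of $y$. Hence $\Phi$ is bounded below on $[y-1,y+1]$. The hypotheses of Lemma 3.1 therefore hold with a fixed $\delta>0$, and $F\ge\kappa+c_0$. This contradicts $F\to\kappa$.

Finally, $u(y)\to p$ follows from Step 1, because a maximizer is determined by its first coordinate. ∎

For small $\delta>0$, the *plateau* of $p\in\mathcal Z$ is the interval
$$P_p:=\{y:|u_1(y)-p_1|\le\delta\}.$$
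For small fixed $\delta$ and large $T$, Proposition 4.3 shows that the plateaus are disjoint subintervals of $[-T,T]$, and that $\Phi$ is bounded below on the rest of $[-T,T]$. Since $\int\Phi=1$, we obtain
$$\sum_{p\in\mathcal Z}|P_p|=2T+O(1). \tag{4.10}$$
From here on, constants may depend on the fixed value of $\delta$.

## 5 Plateau lengths

We call $(T,y)$ a *$p$-sequence* if $T\to\infty$ and $u_1(y)\to p_1$. We pass to subsequences without comment, so that the limit (4.6) exists. An asymptotic estimate that holds along all $p$-sequences holds on all of $P_p$, with an arbitrarily small loss, once $\delta$ is small and $T$ is large. Otherwise one could extract a $p$-sequence violating it.

**Proposition 5.1** (Non-degenerate plateau). *If $s=s_p>0$ and $\delta$ is small, then $|P_p|=s^{-1}\log(1/\mathcal E)+O(1)$.*

*Proof.* Put
$$\Pi:=\langle\phi^-\phi^+/p\rangle,\qquad \Upsilon:=\langle\phi^-,S'(s)\phi^+\rangle.$$
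The left Perron–Frobenius vector of $D(p)S(s)$ is $\phi^-/p$. First order perturbation theory therefore gives $\Upsilon=r_p'(s)\Pi>0$.

*Step 1: The profile.* The Hessian of $M$ at $p$ is $-\frac2K(D(1/p)+C)$, and it is invertible. So (4.7) and (4.5) imply
$$|u(y)-p|\lesssim\Phi(y),\qquad y\in P_p. \tag{5.1}$$
Along a $p$-sequence, (4.7) also shows that $\Delta(z):=\lim(u(y+z)-p)/\Phi(y)$ exists and is a linear combination of $e^{\pm sz}$. Its derivative is $\Delta_i'=-\chi_ih_i*\nu_i^\infty$. Hence
$$\Delta_i(z)=\frac{\chi_i}s\Big(A\phi_i^-\Gamma(1+\chi_is)e^{-sz}-B\phi_i^+\Gamma(1-\chi_is)e^{sz}\Big). \tag{5.2}$$
In particular, $\Delta_1(0)=(A-B)/s$.

*Step 2: The first integral.* Apply (3.3) with $\zeta=(z,\dots,z)$ and expand $M$ at $p$. By (4.9) and (5.1),
$$\lim\frac{\mathcal E}{\Phi(y)^2}=\lim\frac{\Xi}{\Phi(y)^2}-\big\langle\Delta(z),(D(1/p)+C)\Delta(z)\big\rangle. \tag{5.3}$$
By Lemma 3.3 and (4.2), the limit on the right is obtained by integrating $\xi$ against the measures (4.6). The right side is therefore a linear combination of $e^{-2sz}$, $1$ and $e^{2sz}$. The left side does not depend on $z$, so it equals the constant term.

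Set $\Gamma_*:=\Gamma(1+s)\Gamma(1-s)$ and $X:=\frac1K\sum_{i,j}c_{ij}\phi_i^-\phi_j^+\Gamma(1+\chi_is)^2$. We have
$$\langle\phi^-,S(s)\phi^+\rangle=\Pi,\qquad \langle\chi\phi^-,S(s)\phi^+\rangle=0 .$$
Indeed, letting $S(s)$ act to the right and to the left shows that the second expression equals both $\langle\chi\phi^-\phi^+/p\rangle$ and its negative. By Lemma 3.3, the constant term of $\lim\Xi/\Phi(y)^2$ is
$$\frac{2AB}K\sum_{i,j}c_{ij}\phi_i^-\phi_j^+\,\mathbb EJ_{\chi_is}(a_{ij})=2AB\Big(\frac{X-\Gamma_*\Pi}{s^2}+\frac{\Gamma_*\Upsilon}s\Big).$$
By (5.2), the constant term of the quadratic form in (5.3) is $2AB(X-\Gamma_*\Pi)/s^2$. Thus
$$\lim\frac{\mathcal E}{\Phi(y)^2}=\frac{2\Gamma_*\Upsilon}s\,AB .$$
Let $y^*$ be the point with $u_1(y^*)=p_1$. There $\Delta_1(0)=0$, so $A=B=\frac12$. We conclude that
$$\mathcal E\asymp\Phi(y^*)^2. \tag{5.4}$$

*Step 3: Decay of $\Phi$.* We construct a linear functional that isolates the decaying mode. Define the localized functions
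$$\Psi_j:=\sum_i\frac{\phi_i^+}{\Gamma(1+\chi_is)}\Big(\delta_{ij}\frac{h_i}{p_i}-h_{ij}\Big).$$
Their transforms are
$$\widehat\Psi_j(t)=\sum_i\phi_i^+\,\frac{\Gamma(1-\chi_it)}{\Gamma(1+\chi_is)}\,\big(D(1/p)-S(t)\big)_{ij}.$$
The eigenvector equations and $S(t)^{\mathsf T}=S(-t)$ give
$$\widehat\Psi_j(-s)=0,\qquad \sum_j\widehat\Psi_j(s)\phi_j^+=0,\qquad \sum_j\widehat\Psi_j'(-s)\phi_j^-=K\Upsilon. \tag{5.5}$$
By the first identity and $s\le s_0<b$, the function
$$\omega_j(z):=e^{-sz}\int_{-\infty}^z\Psi_j(z')e^{sz'}\,dz'$$
is localized. It satisfies $\omega_j'+s\omega_j=\Psi_j$ and $\widehat\omega_j(t)=\widehat\Psi_j(t)/(t+s)$.

Set $W:=\sum_j\omega_j*\nu_j$. By the other two identities in (5.5), $W(y)/\Phi(y)\to K\Upsilon A$ along $p$-sequences. Write $P_p=[y^-,y^+]$. If $y\le y^*$, then $\Delta_1(0)\ge0$ and so $A\ge\frac12$. Hence $W\asymp\Phi$ on $[y^-,y^*]$.

On the other hand, (4.8), (4.5) and (5.1) give
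$$W'+sW=\sum_i\frac{\phi_i^+}{\Gamma(1+\chi_is)}\Big[\Big(\frac1{p_i}-\frac1{u_i}\Big)h_i*\nu_i+e^{\chi_iy-T}\Big]=O\big((\Phi+\varsigma)\Phi\big).$$
Thus $(\log W)'=-s+O(\Phi+\varsigma)$ on $[y^-,y^*]$, and the error has a bounded integral. By (5.1), $\Phi(y^\pm)\asymp1$. Therefore
$$\Phi(y^*)\asymp e^{-s(y^*-y^-)}.$$

Repeating the argument on $[y^*,y^+]$, with $(s,\phi^+,A)$ and $(-s,\phi^-,B)$ exchanged and with $|W|$ in place of $W$, gives $\Phi(y^*)\asymp e^{-s(y^+-y^*)}$. Multiplying the two relations and using (5.4) yields $\mathcal E\asymp e^{-s|P_p|}$. ∎

**Proposition 5.2** (Degenerate plateau). *If $s_p=0$, then*
$$\lim_{\delta\downarrow0}\ \limsup_{T\to\infty}\ \Big|\,|P_p|\,\mathcal E^{\frac{k_p-1}{2k_p}}-\Lambda_p\Big|=0 .$$

*Proof.* Consider a $p$-sequence and put $x:=u_1(y)-p_1$. Here (4.6) reads $\nu_i^\infty=\phi_i\,dz$. Consequently, locally uniformly in $z$,
$$u_i(y+z)=u_i(y)-\chi_i\Phi(y)\big(\phi_iz+o(1)\big). \tag{5.6}$$
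By (3.3), (4.9) and Lemma 3.3, we have uniformly for bounded $\zeta$ that
$$\mathcal E+\kappa-M\big((u_i(y+\zeta_i))_i\big)=\big(\mathcal V(\zeta)+o(1)\big)\Phi(y)^2, \tag{5.7}$$
where
$$\mathcal V(\zeta):=\frac1{2K}\sum_{i,j}c_{ij}\phi_i\phi_j\,\mathbb E\big(\log a_{ij}+\chi_i\zeta_i+\chi_j\zeta_j+2\gamma\big)^2 .$$
The minimum of $\mathcal V$ is $V_p$. It is attained with $\zeta_1=0$, because adding a constant to all $\zeta_i$ does not change $\mathcal V$.

We use (5.7) twice. First, take a minimizer with $\zeta_1=0$. The left side is then at least $\mathcal E+U_p(x)$, which gives
$$\mathcal E+U_p(x)\le(V_p+o(1))\Phi(y)^2.$$

Second, (4.7) shows that $|\nabla M(u(y))|\lesssim\Phi(y)$. By part 2 of Lemma 2.3, this implies $|u(y)-q(x)|\lesssim\Phi(y)$. By (5.6) there is a bounded $\zeta$ with $u_i(y+\zeta_i)=q_i(x)$ for all $i$. For this choice the left side of (5.7) equals $\mathcal E+U_p(x)$, and $\mathcal V(\zeta)\ge V_p$.

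Combining the two bounds, we obtain along every $p$-sequence
$$\mathcal E+d_px^{2k_p}=(V_p+o(1))\,\Phi(y)^2 .$$
Since $dx/dy=-\Phi$, the length $|P_p|$ equals
$$\int_{-\delta}^\delta\Big(\frac{V_p}{\mathcal E+d_px^{2k_p}}\Big)^{1/2}dx,$$
up to a factor that is arbitrarily close to $1$ for small $\delta$ and large $T$. Substitute $x=(\mathcal E/d_p)^{1/(2k_p)}t$ and use $\mathcal E\to0$ and $k_p\ge2$. ∎

*Proof of Theorem 2.5.* For all $\varepsilon,\eta>0$,
$$\mathcal N(\varepsilon)\le\Big(1+\frac{\varepsilon^2}{\eta^2}\Big)\mathcal E(\eta),\qquad \mathcal E(\eta)\le\mathcal N(\varepsilon)+\eta^2\int_{|x|>\varepsilon}x^{-2}\rho(dx). \tag{5.8}$$

In case (i), (4.10) and Proposition 5.1 give
$$2T=\log(1/\mathcal E)\sum_{p\in\mathcal Z}s_p^{-1}+O(1).$$
Thus $\mathcal E(\eta)\asymp\eta^\alpha$ with $\alpha:=1-\sigma<2\beta\le2$. The first inequality in (5.8), with $\eta=\varepsilon$, gives $\mathcal N(\varepsilon)\lesssim\varepsilon^\alpha$. A dyadic decomposition then bounds the integral in (5.8) by a multiple of $\varepsilon^{\alpha-2}$. Taking $\eta=\varepsilon/L$ with a large constant $L$ in the second inequality gives $\mathcal N(\varepsilon)\gtrsim\varepsilon^\alpha$.

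In case (ii), the plateaus with $k_p=k$ dominate the sum (4.10), by Propositions 5.1 and 5.2. Letting $T\to\infty$ and then $\delta\downarrow0$, we find
$$\lim_{T\to\infty}2T\,\mathcal E^{\frac{k-1}{2k}}=\sum_{p:\,k_p=k}\Lambda_p .$$
Now use (5.8), with $\eta=\varepsilon^{1-t}$ in the first inequality and $\eta=\varepsilon^{1+t}$ in the second, where the integral is at most $\varepsilon^{-2}$. Letting $\varepsilon\downarrow0$ and then $t\downarrow0$ finishes the proof. ∎

## A Example

*Proof of Corollary 2.6.* In normal form we have $K=2$, $c_{12}=c$ and $c_{11}=c_{22}=0$. Hence
$$r_p(t)^2=c^2p_1p_2\,\mathbb E|w|^{2t}\,\mathbb E|w|^{-2t}.$$
With $x_i=cp_i$, the critical points of $M$ solve $x_1=ce^{-x_2}$ and $x_2=ce^{-x_1}$. There is exactly one symmetric solution, given by $x_1e^{x_1}=c$.

If $x_1-x_2=2t\ne0$, then $x_1/x_2=e^{2t}$, so that
$$x_{1}=\frac{te^{t}}{\sinh t},\qquad x_2=\frac{te^{-t}}{\sinh t},\qquad c=\frac t{\sinh t}\,e^{t\coth t}.$$
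The logarithm of the last expression has derivative $1/t-t/\sinh^2t>0$ for $t>0$. So this expression increases from $e$ to $\infty$.

For $c\le e$, the symmetric solution is therefore the only maximizer. For $c>e$ it has $r_p(0)>1$, and $\mathcal Z$ consists of the two asymmetric solutions. In all cases $c^2p_1p_2=\lambda^2$, and $\lambda<1$ unless $c=e$. Theorem 2.5(i) gives the two power laws. For centred real Gaussian weights, $\mathbb E|w|^{2s}\,\mathbb E|w|^{-2s}=1/\cos\pi s$, which gives the formulas for $\sigma$.

Now let $c=e$. Maximizing over $p_2$ leaves the function $p_1-p_1\log p_1+e^{-ep_1}-1$. At $p_1=1/e$ its first three derivatives vanish and the fourth equals $-e^3$. Thus $k_p=2$ and $d_p=e^3/24$. Furthermore, $\phi=(1,1)$ and $V_p=2e\operatorname{Var}\log|w|$. Since
$$\int_{\mathbb R}\frac{dt}{\sqrt{1+t^4}}=\frac{\Gamma(1/4)^2}{2\sqrt\pi},$$
the stated limit is $(\Lambda_p/2)^4$. ∎

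## B Maximizers

*Proof of Lemma 2.3.* We have $\partial_iM(p)=\frac2K(-\log p_i-(Cp)_i)$. This is $+\infty$ at $p_i=0$, and it is negative at $p_i=1$ when $p>0$. So every maximizer is interior and satisfies $p=e^{-Cp}$.

The Hessian at $p$ is $-\frac2K(D(1/p)+C)$. Conjugation by $D(\chi)$ changes the sign of $C$. Hence the Hessian is negative semidefinite if and only if $r_p(0)\le1$, and definite if and only if $r_p(0)<1$. If $r_p(0)=1$, the Perron–Frobenius theorem shows that its kernel is spanned by $\chi\phi$, whose first coordinate is non-zero. This proves part 2.

The function $r_p$ is even because $S(t)^{\mathsf T}=S(-t)$, and analytic because the Perron root is simple. The entries of $S(t)$ are log-convex, so $r_p$ is log-convex by Kingman's theorem [18]. Moreover, if $c_{ij}>0$, then
$$r_p(t)^2\ge p_ip_jc_{ij}^2\,\mathbb Ea_{ij}^t\,\mathbb Ea_{ij}^{-t}\to\infty\qquad(t\uparrow\beta)$$
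by Assumption 2.1. These facts imply part 1.

By part 2 and the implicit function theorem, $q(x)$ and $U_p(x)\ge0$ are analytic near $x=0$. Also $U_p''(0)>0$ exactly when the Hessian is definite. If $U_p\not\equiv0$, then $U_p$ has the form in part 3 and $p$ is isolated in $\mathcal Z$. If $U_p\equiv0$, then $\mathcal Z$ contains an arc through $p$, parametrized by the first coordinate. In that case the non-isolated points of $\mathcal Z$ form a non-empty compact set, and a point of this set with largest first coordinate gives a contradiction. This proves part 3 and the finiteness of $\mathcal Z$.

Finally, let $p,p'\in\mathcal Z$ with $p_1=p_1'$. Define $p^\vee$ and $p^\wedge$ by $\chi p^\vee=\max(\chi p,\chi p')$ and $\chi p^\wedge=\min(\chi p,\chi p')$. The rearrangement inequality gives
$$M(p^\vee)+M(p^\wedge)\ge M(p)+M(p'),$$
so $p^\vee\in\mathcal Z$. If $p_i^\vee=p_i$, the critical point equations give $\sum_jc_{ij}(p_j^\vee-p_j)=0$, and all terms in this sum have the same sign. Equality therefore spreads from $i=1$ to all coordinates, and $p^\vee=p$. In the same way $p^\vee=p'$. ∎

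## C The kernel of the first integral

*Proof of Lemma 3.3.* Clearly $|\xi|\le2$. By interpolation it suffices to prove the bound for $b=1$, and by symmetry we may take $\tau\le\tau'$. We use $v-1=\theta/(\tau\tau')$ and $1/v\le\tau\tau'/\theta$.

If $\tau'\le1$, the definition gives $|\xi|\le\tau\tau'+2\tau\tau'/\theta$.

If $\tau\ge1$, write
$$\xi=\Big(1-\frac1v\Big)+e^{-\tau-\tau'}-\Big(e^{-\tau}-\frac{e^{-\tau v}}v\Big)-\Big(e^{-\tau'}-\frac{e^{-\tau'v}}v\Big).$$
Each bracket lies in $[0,v-1]$. Hence $|\xi|\le(1+3\theta)/(\tau\tau')$.

If $\tau\le1\le\tau'$, write
$$\xi=\int_0^\tau e^{-x}\big(1-e^{-x(v-1)}\big)\,dx-(1-e^{-\tau})e^{-\tau'}+\frac{e^{-\tau'v}}v .$$
Hence $|\xi|\le(\theta+1+\theta^{-1})\,\tau/\tau'$. This proves the bound, which also shows that $J_t$ is analytic for $|\operatorname{Re}t|<1$.

To compute $J_t$, fix $x=\tau\tau'$, so that $v=1+\theta/x$ is fixed too. The classical formula
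$$\int_0^\infty\big(1-e^{-\tau}-e^{-x/\tau}\big)\frac{d\tau}\tau=\log x+2\gamma,$$
applied to $x$ and to $xv^2$, gives
$$\int_0^\infty\xi\,\frac{d\tau}\tau=\int_0^\infty e^{-\tau-x/\tau}\frac{d\tau}\tau+\frac{\theta(\log x+2\gamma)}{x+\theta}-\frac{2\log v}v .$$
For $0<t<1$, integrate against $x^{t-1}dx$ and put $E(t):=\theta^t\,\Gamma(t)\Gamma(1-t)$. By the Beta integral and its derivatives, the three terms contribute
$$\Gamma(t)^2,\qquad E'(t)+2\gamma E(t),\qquad -2E(t)\big(\psi(1+t)+\gamma\big).$$
Since $E'/E=\log\theta+\psi(1+t)-t^{-1}-\psi(1-t)$, their sum is the stated formula. It extends to $-1<t<0$ by analyticity.

With $f(t):=\theta^t\,\Gamma(1-t)/\Gamma(1+t)$, the formula reads
$$J_t=\Gamma(1+t)^2\,\frac{1-f(t)+tf'(t)}{t^2}.$$
Hence $J_0=\frac12f''(0)=\frac12(\log\theta+2\gamma)^2$. ∎
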